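\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\sd}{\mathsf d}
\newcommand{\st}{\mathsf t}
\allowdisplaybreaks

\begin{document}

\title[Optimal rate for the vectorial Allen--Cahn equation]
{Optimal convergence rate of the vectorial Allen--Cahn equation with general multi-well potentials}
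\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the sharp-interface limit of the vectorial Allen--Cahn equation with a fixed multi-well potential. In every dimension, solutions with well-prepared data converge to multiphase mean curvature flow for as long as the latter remains a smooth cluster with triple junctions. For nondegenerate wells the error in $L^1$ and in the energy is $O(\eps)$, and this rate is optimal in $L^1$. The only structural conditions concern the surface tensions; for three wells they reduce to the strict triangle inequality.

This removes the restrictive hypothesis on the potential from a theorem of Fischer and Marveggio, and improves their rate $O(\eps^{1/2})$ to the one they anticipated. The proof combines a relative energy built from solution-dependent phase indicators, a null Lagrangian that counts triple junctions, and a duality argument for the linearized flow.
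\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the limit $\eps\to0$ in the vectorial Allen--Cahn equation
\begin{equation}\label{AC}
\partial_tu_\eps=\Delta u_\eps-\eps^{-2}\partial_uW(u_\eps),\qquad u_\eps:\R^d\times[0,T]\to\R^m,
\end{equation}
where $W\ge0$ vanishes at finitely many points. The equation is a gradient flow of
\[
E_\eps[u]=\int_{\R^d}e\,dx,\qquad e=\frac\eps2|\nabla u|^2+\frac1\eps W(u).
\]
We prove that its solutions follow multiphase mean curvature flow, with an error of order $\eps$ if the wells are nondegenerate. The result applies for instance to $W(u)=|u^3-1|^2$, $u\in\mathbb C$.

For the scalar equation, convergence to mean curvature flow is classical \cite{Chen,DMS,ESS,Ilmanen}. With three or more wells the limit contains triple junctions. Bronsard and Reitich \cite{BR} identified it formally, and S\'aez Trumper \cite{Saez} studied the approximation of an evolving triod for a class of such equations. Laux and Simon \cite{LS} and Steinke \cite{Steinke} obtained weak solutions under the assumption that the energies converge at positive times. Recently, Laux and Takasao \cite{LT} proved unconditional convergence to a Brakke flow for a specially designed, $\eps$-dependent, weakly coupled potential. For general fixed potentials in the plane, Dai, Fu, Wang, and Wang \cite{DFWW} extended Bethuel's elliptic theory \cite{Bethuel} to \eqref{AC}. They describe the limiting energy measure, but do not identify the motion of the phases with mean curvature flow.

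The closest result is that of Fischer and Marveggio \cite{FM}. They prove convergence to a classical solution with rate $O(\eps^{1/2})$, for planar networks and for double bubbles in $\R^3$. They require equal surface tensions, unique minimizing paths, and functions on the state space that calibrate the diffuse energy pointwise. As they note, the last condition excludes $C^2$ potentials with nondegenerate wells. They anticipate the rate $O(\eps)$ and leave open whether a relative energy method can reach it.

We remove these three requirements and obtain the rate $O(\eps)$. Our framework is the relative energy method of \cite{FLS,FHLS,FM}, from which we also take the device of cancelling the discrepancy by the choice of a velocity field. Our calibrations are paired calibrations in the sense of Lawlor and Morgan \cite{LM}. We add two ingredients.

First, we do not calibrate pointwise. At each point we select, on the scale of the transition layer, the pair of phases that best fits the solution. Doing so causes an error at every triple junction of $u_\eps$. A null Lagrangian shows that there are few such junctions unless the relative energy is large. Nothing needs to be known about the profile of $u_\eps$ at a junction.

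Second, the relative energy is quadratic in the displacement of the interfaces, so taking its square root gives only $\eps^{1/2}$. Instead we test with an approximate solution of the backward linearized flow, in the spirit of the Aubin--Nitsche argument for finite elements. The remaining errors are then bounded by the relative energy itself.

\medskip\noindent{\bf Notation.} Constants $c,C>0$ are independent of $\eps$. Integrals without a domain are over $\R^d$. We write $a_\pm=\max\{\pm a,0\}$, and $S(v,w)=v\cdot Sw$ for a symmetric matrix $S$. The distance to the empty set is $+\infty$. We fix a smooth $\varsigma:[0,\infty)\to[0,1]$ with $\varsigma=1$ on $[0,1]$ and $\varsigma=0$ on $[2,\infty)$.

\section{Main results}

Let $\dist_W(v,w)$ be the infimum of $\int\sqrt{2W(\gamma)}\,|\gamma'|$ over all paths from $v$ to $w$. We assume the following.
\begin{itemize}
\item[(A1)] $W\in C^{1,1}_{loc}(\R^m;[0,\infty))$ vanishes exactly at $\alpha_1,\dots,\alpha_N$, $N\ge2$. The surface tensions $\sigma_{ij}=\dist_W(\alpha_i,\alpha_j)$ satisfy $\sigma_{ij}<\sigma_{ik}+\sigma_{kj}$ for distinct $i,j,k$.
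\item[(A2)] For each triple of phases that meet in the limit flow, there are $v_1,\dots,v_N\in\R^2$ such that $|v_k-v_l|=\sigma_{kl}$ if $k,l$ belong to the triple, and $|v_k-v_l|<\sigma_{kl}$ for all other $k\ne l$.
\end{itemize}
For $N\le3$, (A2) follows from (A1). It also holds if the $\sigma_{ij}$ are the edge lengths of a nondegenerate Euclidean simplex: project onto the plane of the triple. This covers equal tensions and the admissible tensions of \cite{FHLS}. The condition prevents a fourth phase from nucleating at a junction.

\begin{definition}\label{def:strong}
Let $d\ge2$. A \emph{smooth solution of multiphase mean curvature flow} on $[0,T]$ is a family of partitions of $\R^d$ into open sets $\Omega_1(t),\dots,\Omega_N(t)$ and a nonempty, uniformly bounded interface $I(t)=\bigcup_i\partial\Omega_i(t)$, with the following properties.
\begin{itemize}
\item[i)] Near each $(x,t)$ with $x\in I(t)$ there are spatial coordinates, smooth in space and time, in which the partition is stationary. It consists there of two half-spaces, or of three planar sectors with angles less than $\pi$ times $\R^{d-2}$. The pieces belong to distinct phases. The set of points of the second kind is denoted by $\Sigma(t)$.
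\item[ii)] The normal velocity of $I(t)\setminus\Sigma(t)$ is its mean curvature vector.
\item[iii)] On $\Sigma(t)$, the unit conormals of the three sheets, weighted by their surface tensions, sum to zero.
\end{itemize}
\end{definition}

For the existence of classical solutions see \cite{BR,DGK}. We write $p=(i,j)$, $i<j$, for a pair of phases, $I_p=\partial\Omega_i\cap\partial\Omega_j$, and $\sigma_p=\sigma_{ij}$. The normal $n_p$ points into $\Omega_j$, and $V_p$ is the normal speed. Set
\[
\bar\chi_i=1_{\Omega_i},\qquad\bar u=\sum_i\alpha_i\bar\chi_i,\qquad\bar E(t)=\sum_p\sigma_p\mathcal H^{d-1}(I_p(t)).
\]
Throughout, $u_\eps$ is a weak solution of \eqref{AC} with $|u_\eps|\le\Lambda$ and $E_\eps[u_\eps(0)]\le E_0$. The bound $\Lambda$ propagates from $t=0$ if, for example, $u\cdot\partial_uW(u)\ge0$ for $|u|\ge\Lambda$. We abbreviate $E_\eps(t)=E_\eps[u_\eps(t)]$. Constants may depend on $W$, $\Lambda$, $E_0$, and the smooth solution.

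\begin{theorem}\label{thm:main}
Let $d\ge2$, let a smooth solution on $[0,T]$ be given, and assume \textup{(A1)--(A2)}. Suppose that $W\in C^2$ has a positive definite Hessian at each well. Then there are $\eps_0,C>0$ such that for $\eps\le\eps_0$
\begin{multline*}
\sup_{t\in[0,T]}\Big(\|u_\eps(t)-\bar u(t)\|_{L^1(\R^d)}+|E_\eps(t)-\bar E(t)|\Big)\\
\le C\Big(\|u_\eps(0)-\bar u(0)\|_{L^1(\R^d)}+\big(E_\eps(0)-\bar E(0)\big)_++\eps\Big).
\end{multline*}
\end{theorem}

This is a consequence of a statement that allows arbitrary behavior at the wells. Let $\phi_i=\dist_W(\cdot,\alpha_i)$ and $r_W=\frac13\min_{i\ne j}|\alpha_i-\alpha_j|$, and define
\begin{equation}\label{lambda}
\Vol(t)=\big|\{|u_\eps(t)-\bar u(t)|>r_W\}\big|,\qquad
\lambda_\eps=\eps+\sup_{|u|\le\Lambda}\frac{\min_i\phi_i(u)}{1+W(u)/\eps}.
\end{equation}
Clearly $\lambda_\eps\to0$. Suppose that for some $q\ge2$ and all $i$
\begin{equation}\label{growth}
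c|u-\alpha_i|^q\le W(u)\le C|u-\alpha_i|^q\quad\text{near }\alpha_i.
\end{equation}
Then $\min_i\phi_i\le CW^{1/2+1/q}$, and hence $\lambda_\eps\le C\eps^{1/2+1/q}$.

\begin{theorem}\label{thm:general}
Let $d\ge2$, let a smooth solution on $[0,T]$ be given, and assume \textup{(A1)--(A2)}. Then there are $\eps_0,C>0$ such that for $\eps\le\eps_0$
\[
\sup_{t\in[0,T]}\Big(\Vol(t)+|E_\eps(t)-\bar E(t)|\Big)\le C\Big(\Vol(0)+\big(E_\eps(0)-\bar E(0)\big)_++\lambda_\eps\Big).
\]
\end{theorem}

In particular, if the data converge in $L^1$ and in energy, then $u_\eps(t)\to\bar u(t)$ in $L^1_{loc}$ and $E_\eps(t)\to\bar E(t)$ for all $t\le T$. So the energy convergence assumed in \cite{LS} holds on $[0,T]$. Every potential admitted in \cite{FM} satisfies (A1)--(A2) and \eqref{growth}. The weaker preparation of the data assumed there makes the right-hand side $O(\eps^{1/2})$. The next proposition provides data for which the rate is $\eps^{1/2+1/q}$, and shows that the $L^1$ rate in Theorem~\ref{thm:main} cannot be improved.

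\begin{proposition}\label{prop:data}
Assume \textup{(A1)--(A2)}.
\begin{itemize}
\item[a)] If \eqref{growth} holds and $\liminf_{|u|\to\infty}W(u)>0$, there are uniformly bounded data with $\Vol(0)+(E_\eps(0)-\bar E(0))_+\le C\eps$. If $q=2$, they also satisfy $\|u_\eps(0)-\bar u(0)\|_{L^1}\le C\eps$.
\item[b)] For all data, $\|u_\eps(t)-\bar u(t)\|_{L^1}\ge r_W\Vol(t)\ge c\eps$ on $[0,T]$.
\end{itemize}
\end{proposition}

Let us state the limits of these results. For degenerate wells, $q>2$, we do not know whether the exponent $\frac12+\frac1q$ is optimal. Quadruple points and topology changes are not covered. We assume smoothness up to $t=0$, whereas \cite{FM} works with a finite degree of regularity. Our proof uses finitely many derivatives, but we have not counted them.

\section{Strategy of the proof}\label{sec:strategy}

We write $u=u_\eps$ and $\lambda=\lambda_\eps$. We assume that $\eps$ is small and that $\Vol(0)<\infty$. By standard parabolic theory, $u$ is $C^1$ for $t>0$, the map $t\mapsto u(t)-u(0)$ is continuous in $H^1$, and
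\begin{equation}\label{basic}
\begin{gathered}
\partial_te=-\eps|\partial_tu|^2+\dv(\eps\nabla u^T\partial_tu),\qquad \ddt E_\eps=-\int\eps|\partial_tu|^2,\\
\int\eps\,\partial_tu\cdot(X\cdot\nabla)u=\int e\dv X-\nabla X:\eps\nabla u^T\nabla u
\end{gathered}
\end{equation}
for compactly supported Lipschitz fields $X$. All functionals below are continuous at $t=0$, so we may argue at positive times.

\subsection{Calibration and velocity}
Let $d_p=\min\{\dist(\cdot,I_p),1\}$ and $r=\min\{\dist(\cdot,\Sigma),1\}$. Fix $c_0>0$ so small that the sets $\{d_p\le3c_0r\}\setminus\Sigma$ are disjoint and lie in $\overline\Omega_i\cup\overline\Omega_j$ for $p=(i,j)$. We also require that on them the nearest point projection $\pi_p$ onto $I_p$ and the signed distance $s_p$ are smooth with bounded derivatives. We extend $n_p$ and $V_p$ by composition with $\pi_p$.

We call $\cC_p=\{d_p\le c_0r\}$ the \emph{wedge} of $p$. Choose cutoffs $\omega_p$, equal to $1$ on $\cC_p$ and supported in $\{d_p\le2c_0r\}$, with $|\nabla\omega_p|+|\partial_t\omega_p|\le C/r$ and $|\nabla^2\omega_p|\le C/r^2$. Note that
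\begin{equation}\label{geo}
x\in\Omega_i,\ k\ne i,\ \dist(x,\Omega_k)\le c_0r\quad\Longrightarrow\quad x\in\cC_p,\ d_p(x)=\dist(x,\Omega_k),
\end{equation}
where $p$ is the pair formed by $i$ and $k$. For $p=(i,j)$ put $\gamma_{jp}=1/\sigma_p$, $\gamma_{ip}=-1/\sigma_p$, and $\gamma_{kp}=0$ for $k\notin p$.

\begin{lemma}\label{lem:geometry}
There are compactly supported Lipschitz fields $\xi_1,\dots,\xi_N,B$ on $\R^d\times[0,T]$ such that $\nabla^2B$ is bounded, $B$ is smooth along $\Sigma$, and $\nu_p:=\sum_i\gamma_{ip}\xi_i$ and $B$ satisfy
\[
\nu_p=n_p\ \text{ on }I_p,\qquad|\nu_p|\le1-cd_p,\qquad B\cdot n_p=V_p\ \text{ in }\cC_p.
\]
\end{lemma}

The proof is in Section~\ref{sec:fields}. Two different interfaces meet only on $\Sigma$, and do so transversally. By compactness,
\begin{equation}\label{trans}
|\nu_p\wedge\nu_{p'}|^2+(1-|\nu_p|)+(1-|\nu_{p'}|)\ge c\qquad(p\ne p').
\end{equation}
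We write $D_t=\partial_t+B\cdot\nabla$, so that $D_t\bar\chi_i=0$. Set $\sd=\eps|D_tu|^2$ and $\cD=\int\sd$.

\subsection{Phase indicators adapted to the solution}
For $p=(i,j)$ let $c^p_k=\frac12(\sigma_{ik}+\sigma_{ij}-\sigma_{jk})$. By (A1),
\begin{equation}\label{ck}
\begin{gathered}
c^p_i=0<c^p_k<\sigma_p=c^p_j\quad(k\notin p),\\
|c^p_k-c^p_l|<\sigma_{kl}\quad(k<l,\ (k,l)\ne p).
\end{gathered}
\end{equation}
Fix a small $\delta>0$. By McShane's extension theorem there is a function $\psi_p^0$, $1$-Lipschitz for $\dist_W$, with $\psi^0_p(\alpha_k)=c^p_k$ for all $k$, that is constant on $\{\phi_k\le\delta\}$ for $k\notin p$. Define
\[
\psi_p=\sigma_p\min\Big\{1,\Big(\frac{\psi_p^0-2\lambda}{\sigma_p-4\lambda}\Big)_+\Big\},\qquad\beta_k=\min\{1,(2-2\phi_k/\delta)_+\},
\]
and
\[
\beta^p_k=\beta_k\ \ (k\notin p),\qquad\beta^p_j=\Big(1-\sum_{k\notin p}\beta_k\Big)\frac{\psi_p}{\sigma_p},\qquad\beta_i^p=1-\sum_{l\ne i}\beta^p_l.
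\]
These functions $\beta^p_l$ take values in $[0,1]$. Since $\psi_p$ is constant on the support of $\beta_k$ for $k\notin p$,
\begin{equation}\label{affine}
\beta^p_l-\gamma_{lp}\psi_p\ \text{ is an affine function of }(\beta_k)_{k\notin p}\text{ with bounded coefficients.}
\end{equation}
The functions $\beta^p_l$ and $\beta_l$ are $C$-Lipschitz for $\dist_W$ and agree on $\{\min_k\phi_k\le2\lambda\}$. Outside this set, \eqref{lambda} gives $\min_k\phi_k(u)\le2\lambda W(u)/\eps$. Hence
\begin{equation}\label{close}
|\beta^p_l(u)-\beta_l(u)|\le C\lambda e.
\end{equation}

At almost every point, $|\partial_v\psi_p(u)|^2\le(1+C_0\lambda)\,2W(u)|\partial_vu|^2$ for all space-time directions $v$. So there is a measurable $\R^m$-valued $a_p$ with
\[
\nabla_{x,t}\psi_p(u)=a_p\cdot\nabla_{x,t}u,\qquad|a_p|^2\le(1+C_0\lambda)\,2W(u).
\]
With $\tilde e=(1+(C_0+1)\lambda)e$, we define the \emph{excess} of the pair $p$ and the matrix $R_p$ by
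\[
f_p=\tilde e-\nu_p\cdot\nabla\psi_p(u)\ge0,\qquad R_p=\eps\nabla u-a_p\otimes\nu_p.
\]

Let $\ell=K\lambda$, where $K\ge1$ is a large constant fixed in Proposition~\ref{prop:coer}. Let $\rho_\ell(x)=c_d\ell^{-d}\exp(-|x|/\ell)$ have integral one, and let $[g](x)$ be the mean of $g$ over $B_\ell(x)$. Define
\[
Y_p=\rho_\ell*\big(f_p+\lambda\exp(-|\cdot|)\big),\qquad Y=\min_pY_p,\qquad\eta_p=\frac{\varsigma(Y_p/Y)}{\sum_{p'}\varsigma(Y_{p'}/Y)}.
\]
The exponential term only serves to make $Y$ positive. Our phase indicators and the total excess are
\[
\chi_i=\sum_p\eta_p\,\beta^p_i(u),\qquad f=\sum_p1_{\{Y_p\le2Y\}}f_p.
\]
Note that $\sum_i\chi_i=1$ and $\eta_pf_p\le f$.

\begin{lemma}\label{lem:point}
With constants independent of $K$, for $p\ne p'$, $k\notin p$, and $\kappa\in(0,1)$,
\begin{gather}
\eps^{-1}|R_p|^2+(d_p+\lambda)e\le Cf_p,\qquad|\nabla\psi_p(u)-e\nu_p|^2\le Cef_p,\label{P1}\\
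e\le C(f_p+f_{p'}),\qquad e\le f_p\ \text{ on }\{\phi_k(u)<\delta\},\label{P2}\\
|\chi_i-\beta_i(u)|+\chi_i(1-\chi_i)\le C\lambda e,\qquad|\chi_i-\beta^p_i(u)|\le C\lambda(f_p+f),\label{P3}\\
[f]\le CY,\qquad\Big|\nabla\chi_i-\sum_p\gamma_{ip}\eta_p\nabla\psi_p(u)\Big|\le Cf,\label{P4}\\
\int\Big|D_t\chi_i-\sum_p\gamma_{ip}\eta_p\,a_p\cdot D_tu\Big|\le C(\kappa+\lambda)\cD+C_\kappa\int Y.\label{P5}
\end{gather}
In particular, $|\nabla\chi_i|\le Ce$ and $\int f\le C\int Y$.
\end{lemma}

\subsection{The main intermediate results}
We measure the error by
\[
\cA=\sum_i\|\chi_i-\bar\chi_i\|_{L^1},\qquad\cE=(E_\eps-\bar E)_++\cA+\lambda.
\]
Since $W\ge c$ away from the wells, \eqref{P3} gives
\begin{equation}\label{AVol}
\cA\le C(\Vol+\lambda),\qquad\Vol\le C(\cA+\lambda).
\end{equation}
The central estimate is static: it does not use the equation.

\begin{proposition}[Coercivity]\label{prop:coer}
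There are $K,C_1,C>0$ such that
\[
\int Y\le C_1(E_\eps-\bar E)+C(\cA+\lambda).
\]
In particular, $\int f+\int Y\le C\cE$ and $\bar E-E_\eps\le C(\cA+\lambda)$.
\end{proposition}

From it we deduce that the error outside the wedges does not concentrate at $\Sigma$. Estimates with a similar purpose occur in the regularity theory of triple junctions \cite{TW}.

\begin{proposition}[Non-concentration]\label{prop:hardy}
For each $c_1>0$ there is $C$ such that
\[
\sum_k\int_{\{\dist(\cdot,\Omega_k)\ge c_1r\}}r^{-1/2}\chi_k+\sum_p\int_{\R^d\setminus\cC_p}d_p^{1/2}\eta_pe\le C\cE.
\]
\end{proposition}

To estimate $\cA$ we use the functionals
\[
\cP_X=\sum_i\int X\cdot\xi_i\,(\chi_i-\bar\chi_i),\qquad\cV=\sum_i\int\min\{\dist(\cdot,\Omega_i),1\}\,\chi_i,
\]
where $X$ is one of the following fields.

\begin{proposition}[Test fields]\label{prop:test}
Let $t_1\in(0,T]$, and let $\varphi^1_p\in C_c^\infty(I_p(t_1)\setminus\Sigma(t_1))$ satisfy $|\varphi_p^1|\le1$. Put $L(t)=L_0+(t_1-t)^{-1/2}$, where $L_0\ge1$ is a geometric constant. There is a field $X$ on $\R^d\times[0,t_1)$, supported in a fixed ball, with the following properties. The constants do not depend on $t_1$ or $\varphi^1$.
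\begin{itemize}
\item[(X1)] $|X|\le C$, $|\nabla X|\le CL$, and $|\nabla^2X|+|\partial_tX|\le CL^2$.
\item[(X2)] $S=\sym(\nabla X-X\otimes B)$ satisfies $|S(n_p,n_p)|\le Cd_p$ in $\cC_p$.
\item[(X3)] $\partial_tX+\Delta X=\dv F+H$. Here $F$ is compactly supported and Lipschitz in $x$, $|F|\le CL\min_pd_p$, and $|H|\le CL^{3/2}r^{-1/2}$. In $\cC_p$, $|\nu_p\cdot H|\le CL$.
\item[(X4)] As $t\to t_1$, $X\to X^1:=\sum_p\omega_p(1+s_pV_p)(\varphi_p^1\circ\pi_p)n_p$ almost everywhere.
\end{itemize}
\end{proposition}

\begin{proposition}[Time evolution]\label{prop:evol}
For $\kappa\in(0,1)$ and $X$ as above,
\begin{align}
\ddt(E_\eps-\bar E-\cP_B)+\tfrac12\cD&\le C\cE,\label{E1}\\
\ddt\cV&\le C(\kappa+\lambda)\cD+C_\kappa\cE,\label{E2}\\
\ddt\cP_X&\le C(\kappa+\lambda)\cD+C_\kappa L^{3/2}\cE.\label{E3}
\end{align}
\end{proposition}

The quantity $E_\eps-\bar E-\cP_B$ plays the role of the relative energy of \cite{FM}. What matters in \eqref{E3} is that $L^{3/2}$ is integrable in time.

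\begin{proposition}[Bulk error]\label{prop:bulk}
For $r_0\in(0,1)$, at each time $t_1\in(0,T]$,
\[
\cA\le C\sup_{\varphi^1}\cP_{X^1}+Cr_0^{1/2}\cE+Cr_0^{-1}\cV+C\lambda,
\]
with $C$ independent of $r_0$.
\end{proposition}

\section{The relative energy argument}

\subsection{Properties of the phase indicators}

\begin{proof}[Proof of Lemma~\ref{lem:point}]
Completing the square gives
\[
f_p=\frac{|R_p|^2}{2\eps}+\frac{2W(u)-|a_p|^2|\nu_p|^2}{2\eps}+(C_0+1)\lambda e\ge\frac{|R_p|^2}{2\eps}+\lambda e.
\]
Since $|\nabla\psi_p(u)|\le\tilde e$, also $f_p\ge(1-|\nu_p|)\tilde e$ and $|\nabla\psi_p(u)-\tilde e\nu_p|^2\le2\tilde ef_p$. This proves \eqref{P1}.

The first bound in \eqref{P2} is clear unless $|\nu_p|$ and $|\nu_{p'}|$ are both close to one. In that case $|\nu_p\wedge\nu_{p'}|\ge c$ by \eqref{trans}. As $R_p$ agrees with $\eps\nabla u$ on $\nu_p^\perp$, we get $\eps|\nabla u|^2\le C(f_p+f_{p'})$. We conclude by $e\le f_p+C(e\,\eps|\nabla u|^2)^{1/2}$. The second bound holds because $\nabla\psi_p(u)=0$ on that set.

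For \eqref{P3} use \eqref{close}, the bound $\beta_i(u)(1-\beta_i(u))\le C\eps e$, and the fact that $\eta_{p'}e\le C(f_p+f)$ for $p'\ne p$.

We have $|\nabla\log Y_p|\le1/\ell$. So if $Y_p\le2Y$ somewhere in $B_\ell(x)$, then $[f_p](x)\le CY_p(x)\le CY(x)$. This gives $[f]\le CY$.

Let $\mathcal M$ be the set where at least two pairs satisfy $Y_p\le2Y$. Outside $\mathcal M$ the $\eta_p$ are locally constant. On $\mathcal M$, by \eqref{P2},
\[
e\le Cf,\qquad\rho_\ell*e\le CY,\qquad|\nabla\eta_p|\le\frac C\ell,\qquad|\partial_t\eta_p|\le\frac CY\sum_{p'}|\partial_tY_{p'}|.
\]
For $\partial=\nabla$ or $\partial=D_t$ we have
\[
\partial\chi_i=\sum_p\eta_p\,\partial\beta^p_i(u)+\sum_p(\beta^p_i-\beta_i)(u)\,\partial\eta_p.
\]
By \eqref{affine} and \eqref{P2}, $|\partial\beta_i^p(u)-\gamma_{ip}a_p\cdot\partial u|\le C(f_p\,\eps|\partial u|^2)^{1/2}$. The left side vanishes almost everywhere outside $\bigcup_{k\notin p}\{\phi_k(u)<\delta\}$, so for $\partial=\nabla$ it is at most $Cf_p$. Moreover $\lambda e|\nabla\eta_p|\le Cf$. With \eqref{close}, this proves \eqref{P4}. It also reduces \eqref{P5} to a bound for $\int\lambda e|\partial_t\eta_p|$.

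Differentiate $Y_p$ using \eqref{basic}, and move spatial derivatives onto $\rho_\ell$. Since $\eps|\partial_tu|^2\le2\sd+Ce$,
\[
\lambda|\partial_tY_p|\le C\rho_\ell*\big(\lambda\eps|\partial_tu|^2+(e\,\eps|\partial_tu|^2)^{1/2}+e\big)\le\rho_\ell*\big(C(\kappa+\lambda)\sd+C_\kappa e\big).
\]
Therefore $\lambda e|\partial_t\eta_p|\le C(\kappa+\lambda)f\,(\rho_\ell*\sd)/Y+C_\kappa f$. The quotient $(\rho_\ell*\sd)/Y$ varies by a bounded factor on balls of radius $\ell$. Hence
\[
\int f\,\frac{\rho_\ell*\sd}Y\le C\int[f]\,\frac{\rho_\ell*\sd}Y\le C\cD.\qedhere
\]
\end{proof}

\subsection{Derivation of the coercivity property}

We use the compactness and lower bound of Baldo \cite{Baldo} in the following local form. Suppose that $\eps_n\to0$, $|u_n|\le\Lambda$, and the energy densities $e_n$ are locally bounded in $L^1$ on an open set. Then a subsequence converges in $L^1_{loc}$ to $\sum_i\alpha_i\tilde\chi_i$, where $\tilde\chi$ is a partition of locally finite perimeter with reduced interfaces $\tilde I_p$, and
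\begin{equation}\label{baldo}
\liminf_n\int\zeta e_n\ge\sum_p\sigma_p\int_{\tilde I_p}\zeta\qquad\text{for all continuous }\zeta\ge0.
\end{equation}
Indeed, $|\nabla\phi_i(u_n)|\le e_n$ gives compactness. It also shows that any limit of the energy measures dominates $\sigma_p\mathcal H^{d-1}$ on each of the essentially disjoint sets $\tilde I_p$.

\begin{proof}[Proof of Proposition~\ref{prop:coer}]
In this proof $C$ is independent of $K$ and of the parameter $\mu$ introduced in Step~2. Let $\zeta$ be a smooth radial mollifier that is positive exactly on $B_1$, and let $\zeta_\ell=\ell^{-d}\zeta(\cdot/\ell)$. Set
\[
\theta_i=\zeta_\ell*\chi_i,\qquad w_i=|\nabla\theta_i|.
\]
Then $w_i\le C/\ell$ and $|\nabla w_i|\le C/\ell^2$.

\emph{Step 1: Comparison with a single pair.} We claim that for all $p$, all $i$, and all $k\notin p$,
\begin{gather}
\big|\nabla\theta_i-\gamma_{ip}\,\zeta_\ell*\nabla\psi_p(u)\big|\le C\sum_{l\notin p}w_l+\frac CK[f_p+f],\label{S1}\\
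w_k\le C(\ell[f_p])^{\frac1{d-1}}[f_p]+\frac CK[f_p+f].\label{S2}
\end{gather}
By \eqref{P3}, $|\nabla\theta_i-\nabla\zeta_\ell*\beta_i^p(u)|\le CK^{-1}[f_p+f]$. Together with \eqref{affine} this gives \eqref{S1}.

For \eqref{S2}, note that $|\nabla\beta_k(u)|\le Cf_p$ by \eqref{P2}. By the coarea formula, some set $U=\{\beta_k(u)>s\}$ with $0<s<1$ has perimeter at most $C\ell^d[f_p](x)$ in $B_\ell(x)$. The relative isoperimetric inequality bounds $|\nabla\zeta_\ell*1_U|(x)$ by the first term in \eqref{S2}. Where $0<\beta_k(u)<1$ we have $f_p\ge e\ge c/\eps$. So $|\beta_k(u)-1_U|\le C\eps f_p$, which contributes at most $CK^{-1}[f_p]$.

\emph{Step 2: A local lower bound for the energy.} On tuples $G=(G_i)\in(\R^d)^N$ with $\sum_iG_i=0$, define the norm
\[
\|G\|=\min\Big\{\sum_p|g_p|:\ G_i=\sum_p\gamma_{ip}g_p\ \text{ for all }i\Big\}.
\]
We claim that for every $\mu>0$ and $K\ge K_0(\mu)$,
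\begin{equation}\label{S3}
\|\nabla\theta\|\le\zeta_\ell*\tilde e+\mu Y\qquad\text{everywhere.}
\end{equation}
Suppose first that $\ell Y(x)\le\kappa$, and choose $p$ with $Y_p(x)=Y(x)$. Then $[f_p+f]\le CY$ at $x$. So \eqref{S1} and \eqref{S2} give
\[
\|\nabla\theta\|\le|\zeta_\ell*\nabla\psi_p(u)|+C\big(\kappa^{\frac1{d-1}}+K^{-1}\big)Y.
\]
This yields \eqref{S3} if $\kappa=\kappa(\mu)$ is small and $K$ is large.

At all other points it suffices to show $\ell\|\nabla\theta\|\le\ell\,\zeta_\ell*e+\mu\kappa$. Suppose this fails along a sequence with $K_n\to\infty$, and rescale the balls of radius $\ell_n$ to $B_1$. The rescaled parameters $\eps_n/\ell_n\le1/K_n$ tend to zero. The integrals $\int\zeta e_n$ are bounded, since $\ell\|\nabla\theta\|\le C$. Let $\tilde\chi$ be a limit partition as in \eqref{baldo}. By \eqref{P3}, the rescaled $\chi_i$ converge to $\tilde\chi_i$ in $L^1(B_1)$. Thus $\ell\nabla\theta_i$ converges to
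\[
\int\zeta\,d\nabla\tilde\chi_i=\sum_p\gamma_{ip}\,\sigma_p\int_{\tilde I_p}\zeta\,\tilde n_p.
\]
This tuple has norm at most $\sum_p\sigma_p\int_{\tilde I_p}\zeta$, which contradicts \eqref{baldo}.

Now choose measurable $g_p(x)$ attaining the minimum in $\|\nabla\theta(x)\|$. Then $|g_p|\le C/\ell$ and $\int|g_p|\le C\sum_i\int|\nabla\chi_i|\le C$. By \eqref{S3},
\[
\st:=\zeta_\ell*\tilde e+\mu Y-\sum_i\xi_i\cdot\nabla\theta_i\ \ge\ \sum_p\big(|g_p|-\nu_p\cdot g_p\big)\ge0.
\]
We have $-\sum_i\int\bar\chi_i\dv\xi_i=\bar E$ and $\|\theta_i-\bar\chi_i\|_{L^1}\le\cA+C\ell$. Integration by parts therefore gives
\begin{equation}\label{S4}
\int\st\le E_\eps-\bar E+C(\cA+\ell)+\mu\int Y.
\end{equation}

\emph{Step 3: Counting junctions.} Put $G_p=\rho_{4\ell}*g_p$ and $M_p=\rho_{4\ell}*|g_p|\le C/\ell$. We claim that
\begin{equation}\label{S5}
\ell\int\sum_{p\ne p'}M_pM_{p'}\le C\int\st+C\ell.
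\end{equation}
The quadratic form $Q(A)=(\tr A)^2-\tr(A^2)$ is a null Lagrangian: $\int Q(\nabla Z)=0$ for compactly supported Lipschitz fields $Z$. Take $Z=\sum_i\xi_i\,\rho_{4\ell}*\theta_i$. Its gradient differs from $A=\sum_p\nu_p\otimes G_p$ by a bounded function with fixed compact support. As $\int M_p\le C$, we get $\int Q(A)\le C$. The diagonal terms in $Q(A)$ cancel, so
\[
Q(A)=\sum_{p\ne p'}(\nu_p\wedge\nu_{p'})\cdot(G_p\wedge G_{p'}).
\]
Let $\st_p=M_p-\nu_p\cdot G_p$. Since $\nu_p$ is Lipschitz, $\int\st_p\le\int\st+C\ell$. Since $|G_p|\le M_p$ and $|\nu_p|\le1$,
\[
|G_p-M_p\nu_p|^2\le2M_p\st_p,\qquad(1-|\nu_p|)M_p\le\st_p.
\]
Each term of $Q(A)$ is therefore at least
\[
M_pM_{p'}|\nu_p\wedge\nu_{p'}|^2-M_{p'}(2M_p\st_p)^{1/2}-M_p(2M_{p'}\st_{p'})^{1/2}.
\]
By \eqref{trans}, Young's inequality, and $M_p\le C/\ell$, this is at least $cM_pM_{p'}-C\ell^{-1}(\st_p+\st_{p'})$. Integrating proves \eqref{S5}.

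\emph{Step 4: Conclusion.} By \eqref{S1} and the Lipschitz continuity of $\nu_p$, every $p$ satisfies
\begin{equation}\label{S6}
\zeta_\ell*f_p\le\st+C\sum_{k\notin p}w_k+\frac CK[f_p+f]+C\ell[e].
\end{equation}
For $b\in(0,1)$ and $k\notin p$ we have
\begin{equation}\label{S7}
w_k\le Cb[f_p]+\frac CK[f_p+f]+C_b\,\ell^{-1}(\ell w_k)^{2d+2}.
\end{equation}
Indeed, if $\ell[f_p]\le b^{d-1}$, this follows from \eqref{S2}. Otherwise either $w_k\le b[f_p]$, or $\ell w_k\ge b^d$ and the last term suffices.

The function $\ell w_k$ is bounded and $C/\ell$-Lipschitz. Hence
\[
(\ell w_k(y))^{d+1}\le C[\ell w_k](y)\le C\exp\Big(\frac{|x-y|}{4\ell}\Big)\,\ell\,(\rho_{4\ell}*w_k)(x)
\]
for all $x,y$. Squaring and integrating against $\rho_\ell(x-y)$ gives
\[
\rho_\ell*(\ell w_k)^{2d+2}\le C\ell^2(\rho_{4\ell}*w_k)^2.
\]
Insert \eqref{S7} into \eqref{S6} and convolve with $\rho_\ell$. Both $\rho_\ell*\zeta_\ell*f_p$ and $\rho_\ell*[f_p]$ are comparable to $\rho_\ell*f_p$. So for a fixed small $b$ and all large $K$ we may absorb the terms with $f_p$. We obtain, for every $p$,
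\[
Y\le Y_p\le C\rho_\ell*\Big(\st+\frac fK+\ell e+\lambda\exp(-|\cdot|)\Big)+C\ell\sum_{k\notin p}(\rho_{4\ell}*w_k)^2.
\]
At each point choose $p$ for which $M_p$ is largest. For $k\notin p$ we have $w_k\le C\sum_{p'\ne p}|g_{p'}|$, so the last sum is at most $C\sum_{p'\ne p}M_pM_{p'}$. Integrating and using \eqref{S5} gives
\[
\int Y\le C\int\st+\frac CK\int Y+C\ell.
\]
Now insert \eqref{S4}, choose $\mu$ small, and then choose $K\ge K_0(\mu)$ large.
\end{proof}

From now on $K$ is fixed, and constants may depend on it.

\subsection{Non-concentration at the junctions}

\begin{proof}[Proof of Proposition~\ref{prop:hardy}]
Outside a fixed neighborhood of $\Sigma$, both integrands are bounded by $C(|\chi-\bar\chi|+f)$. It thus suffices to work in a small chart $(x_1,x_2,z)$ with $\Sigma=\{x_1=x_2=0\}$, and with a cutoff $\zeta$ supported in the chart. We write $\partial_1,\partial_2$ for the coordinate vector fields. If $I_p$ stays away from the chart, then $\eta_pe\le Cf$ there by \eqref{P1}.

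If the phase $k$ does not occur in the chart, then $|\nabla\chi_k|\le Cf$ by \eqref{P4}. The bounded field $Z=\zeta\,(x_1^2+x_2^2)^{-1/4}(x_1\partial_1+x_2\partial_2)$ satisfies $\dv Z\ge c\zeta r^{-1/2}-C$. Testing $\nabla\chi_k$ with it gives $\int\zeta r^{-1/2}\chi_k\le C\cE$.

Otherwise, after a linear change of coordinates, $\Omega_k=\{x_1>0,\ x_2>0\}$. It is bounded by sheets $I_p\subset\{x_2=0\}$ and $I_{p'}\subset\{x_1=0\}$. Orient $\nu_p$ and $\nu_{p'}$ into $\Omega_k$. By \eqref{P1} and \eqref{P4},
\begin{equation}\label{gradk}
\nabla\chi_k=\frac{\eta_p}{\sigma_p}\Big(e\nu_p+O\big(\sqrt{ef_p}\big)\Big)+\frac{\eta_{p'}}{\sigma_{p'}}\Big(e\nu_{p'}+O\big(\sqrt{ef_{p'}}\big)\Big)+O(f).
\end{equation}
Let $g=\frac\pi2+\arctan$. Define $Z=\zeta\,|x_2|^{1/2}g(x_1/|x_2|)\,\partial_1$ on $\{x_2<0\}$, and $Z=0$ elsewhere. In a small chart, $\partial_1\cdot\nu_{p'}\ge c$, $|\partial_1\cdot\nu_p|\le Cd_p$, and $|x_2|\le Cd_p$. Therefore
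\[
Z\cdot\nabla\chi_k\ge-C\eta_pd_p^{1/2}\big(d_pe+\sqrt{ef_p}\big)-Cf\ge-Cf.
\]
On $\{x_2<0\}$ we have $\bar\chi_k=0$ and $\dv Z=\zeta|x_2|^{-1/2}g'(x_1/|x_2|)+O(1)$. Integrating by parts, we find
\[
\int_{\{x_2<0\}}\zeta\,|x_2|^{-1/2}g'(x_1/|x_2|)\,\chi_k\le C\int f+C\cA\le C\cE.
\]
The same holds with $x_1$ and $x_2$ exchanged. A point with $\dist(x,\Omega_k)\ge c_1r$ satisfies $x_2<0$ and $|x_1|\le C|x_2|$, or the symmetric condition. This proves the first bound.

For the second bound, let $Z=w(\partial_1+\partial_2)$ with
\[
w=\zeta r^{1/2}\Big(1-\varsigma\Big(\frac{2\dist(\cdot,\partial\Omega_k)}{c_0r}\Big)\Big).
\]
By \eqref{gradk}, $Z\cdot\nabla\chi_k\ge cw(\eta_p+\eta_{p'})e-Cf$. Since $Z$ vanishes on $\partial\Omega_k$,
\[
\int w(\eta_p+\eta_{p'})e\le C\int f+C\int_{\{w\ne0\}\cup\{\nabla w\neq0\}}r^{-1/2}|\chi_k-\bar\chi_k|\le C\cE.
\]
Here we used the first bound with $c_1=c_0/2$, for $\chi_k$ outside $\Omega_k$ and for the other phases inside $\Omega_k$. Finally, a point outside $\cC_p$ lies in at most one other wedge. So it has distance at least $c_0r$ from $\partial\Omega_k$ for one of the two phases $k\in p$. As $d_p\le r$ in the chart, the claim follows.
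\end{proof}

\subsection{Time evolution}

\begin{proof}[Proof of Proposition~\ref{prop:evol}]
\emph{Step 1: Transport.} For a Lipschitz function $\vartheta$, the relation $D_t\bar\chi_i=0$ gives
\begin{equation}\label{T0}
\ddt\int\vartheta(\chi_i-\bar\chi_i)=\int\vartheta D_t\chi_i+\int\big(\partial_t\vartheta+\dv(\vartheta B)\big)(\chi_i-\bar\chi_i).
\end{equation}
Take $\vartheta=\min\{\dist(\cdot,\Omega_i),1\}$. For $i\in p$ we have $\vartheta\le d_p$, so $\vartheta\eta_p|a_p||D_tu|\le C\sqrt{f\sd}$ by \eqref{P1}. With \eqref{P5} this proves \eqref{E2}.

Next take $\vartheta=X\cdot\xi_i$, where $X$ is any bounded Lipschitz field with compact support. We use \eqref{P5}, the identity $(X\cdot\nu_p)a_p=\eps(X\cdot\nabla)u-R_pX$, and $\eta_p|R_p||D_tu|\le C\sqrt{f\sd}$. This gives
\begin{multline}\label{T1}
\ddt\cP_X=\int\eps(X\cdot\nabla)u\cdot D_tu+\sum_i\int\xi_i\cdot\partial_tX\,(\chi_i-\bar\chi_i)\\
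+O\Big(\|X\|_\infty\big((\kappa+\lambda)\cD+C_\kappa\cE\big)+\|\nabla X\|_\infty\cA\Big).
\end{multline}

\emph{Step 2: The stress tensor.} Let $g$ be a function and $S$ a symmetric matrix field. Suppose both are Lipschitz with compact support, and $S(n_p,n_p)=0$ on $I_p$. From $\eps\nabla u=a_p\otimes\nu_p+R_p$ we get
\[
\eps\nabla u^T\nabla u=2\sym\big(\nu_p\otimes\nabla\psi_p(u)\big)-\eps^{-1}|a_p|^2\nu_p\otimes\nu_p+\eps^{-1}R_p^TR_p.
\]
Moreover $e=\nu_p\cdot\nabla\psi_p(u)+O(f_p)$. Multiply by $\eta_p$, sum over $p$, and use \eqref{P4}:
\[
ge-S:\eps\nabla u^T\nabla u=\sum_i(g\xi_i-2S\xi_i)\cdot\nabla\chi_i+O\Big(\sum_p|S(\nu_p,\nu_p)|\eta_pe+(|g|+|S|)f\Big).
\]
Writing $\chi_i=\bar\chi_i+(\chi_i-\bar\chi_i)$ and integrating, we obtain
\begin{multline}\label{T2}
\int ge-S:\eps\nabla u^T\nabla u=\sum_p\sigma_p\int_{I_p}g-\sum_i\int\dv(g\xi_i-2S\xi_i)(\chi_i-\bar\chi_i)\\
+O\Big(\sum_p\int|S(\nu_p,\nu_p)|\eta_pe+(\|g\|_\infty+\|S\|_\infty)\cE\Big).
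\end{multline}

\emph{Step 3: The energy.} By \eqref{basic},
\[
\ddt E_\eps=-\cD+\int\eps(B\cdot\nabla)u\cdot D_tu+\int e\dv B-\nabla B:\eps\nabla u^T\nabla u.
\]
By \eqref{T1} with a small fixed $\kappa$, the first integral is at most $\ddt\cP_B+\frac12\cD+C\cE$.

To the second integral we apply \eqref{T2} with $g=\dv B$ and $S=\sym\nabla B$. Since $B\cdot n_p=V_p$ in $\cC_p$, we have $S(n_p,n_p)=0$ on $I_p$. Hence $|S(\nu_p,\nu_p)|\le Cd_p$, and $g$ equals the tangential divergence of $B$ on $I_p$. So the second integral is $\ddt\bar E+O(\cE)$. This proves \eqref{E1}.

\emph{Step 4: The test fields.} Let $X$ and $S$ be as in Proposition~\ref{prop:test}, and let $g=\dv X$. By \eqref{basic},
\[
\int\eps(X\cdot\nabla)u\cdot D_tu=\int ge-S:\eps\nabla u^T\nabla u.
\]
We evaluate the terms in \eqref{T2}. On $I_p$, (X2) gives $g=\dv_{I_p}X+V_p\,X\cdot n_p$. So $\sum_p\sigma_p\int_{I_p}g=0$, by the first variation formula and Definition~\ref{def:strong}~ii), iii). Next,
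\[
\dv(g\xi_i-2S\xi_i)=-\xi_i\cdot\Delta X+O(L).
\]
In $\cC_p$ we have $|\nu_p-n_p|\le Cd_p$, and thus $|S(\nu_p,\nu_p)|\le CLd_p$. Everywhere, (X1) and (X2) give
\[
|S(\nu_p,\nu_p)|\le C\min\{L,L^2d_p\}\le CL^{3/2}d_p^{1/2}.
\]
By \eqref{P1} and Proposition~\ref{prop:hardy}, the error in \eqref{T2} is $O(L^{3/2}\cE)$. With \eqref{T1} and (X3) we arrive at
\[
\ddt\cP_X\le\sum_i\int\xi_i\cdot(\dv F+H)(\chi_i-\bar\chi_i)+C(\kappa+\lambda)\cD+C_\kappa L^{3/2}\cE.
\]
Since $F$ vanishes on $I$, integration by parts bounds its contribution by $CL\cA+CL\int e\min_pd_p\le CL\cE$.

In $\Omega_i$, the integrand involving $H$ equals $\sum_{k\ne i}(\xi_k-\xi_i)\cdot H\,\chi_k$. If $\dist(x,\Omega_k)\le c_0r$, the coefficient of $\chi_k$ is $O(L)$ by \eqref{geo} and (X3). Otherwise it is $O(L^{3/2}r^{-1/2})$, and Proposition~\ref{prop:hardy} applies. This proves \eqref{E3}.
\end{proof}

\subsection{Convergence of the phase indicators}

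\begin{proof}[Proof of Proposition~\ref{prop:bulk}]
For $y\in I_p$ let $s_0(y)=\min\{r_0,c_0r(y)/2\}$, and set
\[
\mathcal N_p=\{y+sn_p(y):\ y\in I_p,\ |s|<s_0(y)\}\subset\cC_p.
\]
Let $c_1=c_0/4$. Suppose that $x\in\Omega_i$ and $k\neq i$, and that $x$ is not in the set $\mathcal N_p$ of the pair formed by $i$ and $k$. Then $\dist(x,\Omega_k)\ge\min\{r_0,c_1r\}$ by \eqref{geo}. Such points satisfy either $\dist(x,\Omega_k)\ge c_1r_0$, or $\dist(x,\Omega_k)\ge c_1r$ and $r<r_0$. By Proposition~\ref{prop:hardy}, the integral of $\chi_k$ over all of them is at most $C\mathcal B$, where
\[
\mathcal B=r_0^{1/2}\cE+r_0^{-1}\cV.
\]

For $p=(i,j)$ and $y\in I_p$, define
\[
h_p^-=\int_{-s_0}^0\chi_j(y+sn_p)\,ds,\qquad h_p^+=\int_0^{s_0}(1-\chi_j)(y+sn_p)\,ds.
\]
In $\mathcal N_p$, the Jacobian of normal coordinates and the factors $1+s_pV_p$ and $\nu_p\cdot n_p$ are all $1+O(r_0)$. Hence
\[
\cA\le C\sum_p\int_{I_p}(h_p^-+h_p^+)+C\mathcal B,\qquad\cP_{X^1}=\sum_p\sigma_p\int_{I_p}\varphi_p^1\,(h_p^--h_p^+)+O(\mathcal B).
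\]
The supremum over $\varphi^1$ thus controls $\int_{I_p}|h_p^--h_p^+|$. It remains to estimate $\int_{I_p}\min\{h_p^-,h_p^+\}$.

On a fixed fiber let $v=\int_{-s_0}^{s_0}(\partial_s\chi_j)_-\,ds$. Suppose $v\le\frac14$. If $\chi_j(y)\le\frac12$, then $\chi_j\le\frac34$ for $s<0$. Otherwise $\chi_j\ge\frac14$ for $s>0$. If instead $v>\frac14$, then $h_p^\pm\le s_0\le4s_0v$. In every case
\[
\min\{h_p^-,h_p^+\}\le4s_0v+4\int_{-s_0}^{s_0}\chi_j(1-\chi_j)\,ds.
\]
By \eqref{P3}, the last term integrates to $O(\lambda)$. In $\cC_p$ we have $n_p\cdot\nabla\psi_p(u)\ge-f_p-Cd_pe\ge-Cf_p$. So \eqref{P4} gives
\[
(\partial_s\chi_j)_-\le Cf+C\sum_{p'\ne p}\eta_{p'}e.
\]
The set $\mathcal N_p$ lies outside $\cC_{p'}$, and there $s_0\le Cr_0^{1/2}r^{1/2}\le Cr_0^{1/2}d_{p'}^{1/2}$. Proposition~\ref{prop:hardy} now yields $\int_{I_p}s_0v\le Cr_0^{1/2}\cE$.
\end{proof}

\subsection{Proof of the main theorems}

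\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $\mathcal K(t)=\cE(0)+\int_0^t(t-s)^{-3/4}\cE(s)\,ds$. Integrate \eqref{E1}, and use $|\cP_B|\le C\cA$ and $\bar E-E_\eps\le C(\cA+\lambda)$. This gives
\begin{equation}\label{G1}
\cE(t)+\int_0^t\cD\le C\cA(t)+C\mathcal K(t).
\end{equation}
Next integrate \eqref{E2} and \eqref{E3} up to $t_1=t$, using (X4) and dominated convergence. As $\cV(0)+|\cP_X(0)|\le C\cA(0)$, we get
\[
\cV(t)+\sup_{\varphi^1}\cP_{X^1}(t)\le C(\kappa+\lambda)\int_0^t\cD+C_\kappa\mathcal K(t).
\]
Proposition~\ref{prop:bulk} then shows
\[
\cA(t)\le Cr_0^{1/2}\cE(t)+Cr_0^{-1}(\kappa+\lambda)\int_0^t\cD+C_{\kappa,r_0}\mathcal K(t).
\]
Insert this into \eqref{G1}. Choose $r_0$ small, and then $\kappa$ and $\eps_0$ small, so that the first two terms are absorbed. We obtain $\cE\le C\mathcal K$ on $[0,T]$. The function $\cE$ is bounded for fixed $\eps$, so the Gronwall inequality with weakly singular kernel \cite[Lemma~7.1.1]{Henry} gives $\cE(t)\le C\cE(0)$. We conclude by \eqref{AVol} and the lower bound for $E_\eps-\bar E$ in Proposition~\ref{prop:coer}.
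\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Here $\lambda\le C\eps$ and $r_W\Vol(0)\le\|u(0)-\bar u(0)\|_{L^1}$. In view of Theorem~\ref{thm:general}, it remains to control the distance of $u$ to the wells.

Let $w:\R^m\to[0,\infty)$ be smooth and positive off the wells, with $w(u)=|u-\alpha_i|$ near each $\alpha_i$. Near the wells, $w$ is convex and $\partial_uw\cdot\partial_uW\ge cw$. Away from them, $W\ge c$. Kato's inequality therefore gives, in distributions,
\[
(\partial_t-\Delta)w(u)\le-c\eps^{-2}w(u)+C\eps^{-1}e.
\]
By Duhamel's formula, $\|w(u(t))\|_{L^1}\le\|w(u(0))\|_{L^1}+C\eps E_0$. Finally, $w(u)\le C|u-\bar u|$ and $\|u-\bar u\|_{L^1}\le C\|w(u)\|_{L^1}+C\Vol$.
\end{proof}

\section{Construction of the calibration and of the test fields}\label{sec:fields}

Near a point of $\Sigma$, let $\tau_p$ be the inner conormals of the three sheets, and let $J$ be a rotation by $\pi/2$ in the normal plane of $\Sigma$. In local computations we reorient the three pairs so that $n_p=J\tau_p$ on $\Sigma$. Then $\sum_p\sigma_pn_p=0$, and up to a factor this is the only linear relation between the three normals. The fields we construct do not depend on these orientations. Let $\pi_\Sigma$ be the nearest point projection onto $\Sigma$, and let $x_\Sigma=x-\pi_\Sigma x$.

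\subsection{The calibration and the velocity}

\begin{proof}[Proof of Lemma~\ref{lem:geometry}]
The conditions on $(\xi_i)$ are preserved by partitions of unity, so a local construction suffices. Away from $I$ take $\xi_k=0$. Near a point of $I_p\setminus\Sigma$ take $\xi_k=(1-d_p)c^p_kn_p$, which is admissible by \eqref{ck}.

Near a point of $\Sigma$, start from the points $v_k$ of (A2). The triangle formed by the three phases that meet there is nondegenerate. So we can move its vertices, as Lipschitz functions of $(x,t)$, to give its sides the lengths $\sigma_p(1-d_p)$. The other points stay fixed, and the strict inequalities persist in a small neighborhood.

On each sheet $I_p$ choose a Lipschitz field of linear isometries $O:\R^2\to\R^d$ that maps the side belonging to $p$ onto $\sigma_pn_p$. Since $\sum_p\sigma_pn_p=0$, the three fields can be chosen to agree on $\Sigma$. The sheets are transversal, so $O$ is Lipschitz on their union. Extend it as a Lipschitz map, orthonormalize, and set $\xi_k=Ov_k$.

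We turn to $B$. The charts of Definition~\ref{def:strong} and a partition of unity give a smooth, compactly supported field $\tilde B$ whose flow transports the partition. Along this flow, the derivative of $n_p$ is
\[
-\nabla\tilde B^Tn_p+(n_p\cdot\nabla\tilde B\,n_p)n_p.
\]
Differentiating $\sum_p\sigma_pn_p=0$ gives $\sum_p\sigma_p(n_p\cdot\nabla\tilde B\,n_p)n_p=0$ on $\Sigma$. So the three numbers $n_p\cdot\nabla\tilde B\,n_p$ have a common value $\mu$.

Let $B_0=\tilde B-(\mu\circ\pi_\Sigma)x_\Sigma$ near $\Sigma$, interpolated smoothly to $\tilde B$ further away. Then $V_p-B_0\cdot n_p$ vanishes on $\Sigma$ together with its gradient. Hence
\[
B=B_0+\sum_p\omega_p(V_p-B_0\cdot n_p)n_p
\]
has the required properties.
\end{proof}

\subsection{The test fields}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
On $\Sigma$, define a smooth linear form on the normal plane by
\[
l_p(b)=\sym(b\otimes B)(\tau_p,n_p)+b\cdot\partial_{\tau_p}n_p.
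\]

\emph{Step 1: An approximate backward heat flow on the cluster.} We construct functions $\varphi_p$ on $I_p(t)$, $t<t_1$, that converge to $\varphi_p^1$ off $\Sigma$ as $t\to t_1$. In smooth time-dependent charts they will satisfy
\begin{equation}\label{H1}
|\partial_t^a\nabla^k\varphi_p|\le CL^{2a+k}\quad(2a+k\le3),\qquad|\partial_t\varphi_p+\Delta_{I_p}\varphi_p|\le CL.
\end{equation}
On $\Sigma$ there will be a normal vector $b$ and a number $\varpi$, both independent of $p$, with
\begin{equation}\label{H2}
\varphi_p=b\cdot n_p,\qquad\partial_{\tau_p}\varphi_p=\varpi+l_p(b).
\end{equation}
The construction is Levi's parametrix \cite{Friedman} combined with a reflection. By linearity and a partition of unity, we may assume that $\varphi^1$ is supported in one chart.

Near $\Sigma$ we use coordinates $y=(s,z)$ on each sheet. Here $s\ge0$ is the intrinsic distance to $\Sigma(t)$, and $z$ are coordinates of the foot point, transported by the flow of $\tilde B$. The metrics have the form $g_p=ds^2+\hat g_p(s,z,t)$, and they coincide at $s=0$. For a point $y'=(s',z')$ on the sheet $p'$, let $y'_*=(-s',z')$ and $g'=g_{p'}(y',t_1)$, and put
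\[
\Gamma_{p',y'}(y,t)=\frac{\sqrt{\det g'}}{(4\pi(t_1-t))^{(d-1)/2}}\exp\Big(-\frac{g'(y,y)}{4(t_1-t)}\Big).
\]
This kernel is even in $s$. Let $\mathsf S$ be the $3\times3$ matrix that acts as the identity on $\Pi=\{v:\sum_p\sigma_pv_p=0\}$ and maps $(1,1,1)$ to its negative. Define
\[
\varphi^0_p(y,t)=\zeta(y)\sum_{p'}\int\Big(\delta_{pp'}\Gamma_{p',y'}(y-y',t)+\mathsf S_{pp'}\Gamma_{p',y'}(y-y'_*,t)\Big)\varphi^1_{p'}(y')\,dy'.
\]
Here $\zeta$ is a fixed cutoff in the chart, equal to one on the support of $\varphi^1$ and independent of $s$ near $s=0$.

The derivative bounds in \eqref{H1} and the convergence as $t\to t_1$ follow from the Gaussian form of the kernels. We have $|g_p(y,t)-g'|\le C(|y-y'|+t_1-t)$ if $p=p'$. For all $p,p'$ the same holds with $y'_*$ in place of $y'$, because $|y-y'_*|\ge s+s'$. So freezing the coefficients produces an error $O(L)$, as do the first-order terms and the cutoff. Thus $\varphi^0$ satisfies \eqref{H1}.

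At $s=0$, the vector $(\varphi^0_p)_p$ lies in the range $\Pi$ of $\mathrm{Id}+\mathsf S$. Hence $\varphi_p^0=b\cdot n_p$ for a unique normal vector $b(z,t)$. The vector $(\partial_s\varphi_p^0)_p$ lies in the range of $\mathrm{Id}-\mathsf S$, so it equals $\varpi(1,1,1)$ for some $\varpi(z,t)$. Therefore
\[
\varphi_p=\varphi_p^0+s\,\varsigma(Ls)\,l_p(b)
\]
satisfies \eqref{H2}. The correction obeys the derivative bounds of \eqref{H1} with one power of $L$ to spare, so \eqref{H1} persists. For a chart away from $\Sigma$ we transport coordinates by the flow of $\tilde B$, omit the reflected term, and have $b=0$, $\varpi=0$.

\emph{Step 2: Extension to $\R^d$.} Choose $L_0$ so large that $2/L_0$ is below the radius of a tubular neighborhood of $\Sigma$. With $b$, $\varpi J$, and $B$ evaluated at $\pi_\Sigma x$, set
\[
X_0=\varsigma(Lr)\big(b+\varpi Jx_\Sigma+\sym(b\otimes B)x_\Sigma\big).
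\]
By \eqref{H1}, \eqref{H2}, and $|x_\Sigma|\le2/L$ on its support, $X_0$ satisfies the bounds in (X1). Let
\[
\Phi_p=(1+s_pV_p)\,\varphi_p\circ\pi_p,\qquad h_p=\Phi_p-X_0\cdot n_p,\qquad X=X_0+\sum_p\omega_ph_pn_p.
\]
On $\Sigma$, the conditions \eqref{H2} and $B\cdot n_p=V_p$ give $h_p=0$ and
\[
\partial_{n_p}h_p=\varphi_pV_p-(b\cdot n_p)(B\cdot n_p)=0,\qquad\partial_{\tau_p}h_p=\partial_{\tau_p}\varphi_p-\varpi-l_p(b)=0.
\]
Hence $|h_p|\le C\min\{1,L^2r^2\}$ and $|\nabla h_p|\le C\min\{L,L^2r\}$. These bounds compensate for the derivatives of $\omega_p$, and (X1) follows. Property (X4) holds because the support of $X_0$ shrinks to $\Sigma$. In $\cC_p$ we have $X\cdot n_p=\Phi_p$, so $S(n_p,n_p)=-s_pV_p^2\,\varphi_p\circ\pi_p$. This is (X2).

It remains to check (X3). The metric of the surface parallel to $I_p$ at distance $s_p$ differs from that of $I_p$ by $O(s_p)$. So \eqref{H1} gives
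\[
(\partial_t+\Delta)\Phi_p=s_pA_p:\nabla^2\Phi_p+O(L)
\]
on the support of $\omega_p$, with a smooth symmetric matrix field $A_p$. Put
\[
F=\sum_p\omega_ps_p\,n_p\otimes A_p\nabla\Phi_p,\qquad H=\partial_tX+\Delta X-\dv F.
\]
Then $|F|\le CL\min_pd_p$. Since $\omega_ps_p$ is Lipschitz,
\[
\dv F=\sum_p\omega_ps_p(A_p:\nabla^2\Phi_p)n_p+O(L).
\]
Where $r\ge2/L$, we have $X=\sum_p\omega_p\Phi_pn_p$. There $H=O(L)$ in the wedges, and $H=O(L/r)=O(L^{3/2}r^{-1/2})$ elsewhere. Where $r\le2/L$, we have $|H|\le CL^2\le CL^{3/2}r^{-1/2}$. In $\cC_p$, the identity $X\cdot n_p=\Phi_p$ gives $n_p\cdot H=O(L)$. Finally, $|(\nu_p-n_p)\cdot H|\le CrL^2\le CL$ in the part of $\cC_p$ where $r\le 2/L$. This proves (X3).
\end{proof}

\section{Construction of well-prepared initial data}

\begin{proof}[Proof of Proposition~\ref{prop:data}]
a) Under our assumptions, any two wells are joined by a minimizing geodesic for $\dist_W$. If it avoids the other wells, it can be parametrized as a heteroclinic connection; see \cite{MS,ZS}. By the strict triangle inequality, it does avoid them. So for $p=(i,j)$ there is $U_p:\R\to\R^m$, joining $\alpha_i$ to $\alpha_j$, with $|U_p'|^2=2W(U_p)$ and $\int2W(U_p)=\sigma_p$.

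By minimality, $y(s)=\phi_i(U_p(s))$ satisfies $y'=2W(U_p)$. By \eqref{growth}, $y'\ge cy^{2q/(q+2)}$ near $-\infty$. The same argument applies at $+\infty$. So the distance of $U_p(s)$ to its limit is at most $h(|s|)$, where $h(s)=C\exp(-cs)$ for $q=2$ and $h(s)=C(1+s)^{-2/(q-2)}$ for $q>2$. With the geometry at time $0$, define
\[
u_\eps(0)=\alpha_1+\big(1-\varsigma(r/\eps)\big)\Big(\bar u-\alpha_1+\sum_p\omega_p\big(U_p(s_p/\eps)-\bar u\big)\Big).
\]
The set $\{r\le2\eps\}$ has volume $O(\eps^2)$, and the energy density there is $O(1/\eps)$. Outside this set, the energy in $\cC_p$ is at most
\[
\sigma_p\mathcal H^{d-1}(I_p)+C\eps\int_\R|s|\,W(U_p)\,ds.
\]
Where $0<\omega_p<1$, the density is at most $C\eps^{-1}h(c_0r/\eps)^q+C\eps r^{-2}h(c_0r/\eps)^2$. Its integral is at most
\[
C\eps+C\eps\int_1^\infty\big(s\,h(c_0s)^q+s^{-1}h(c_0s)^2\big)\,ds\le C\eps.
\]
Elsewhere the energy density vanishes. The bounds on $\Vol(0)$ and, for $q=2$, on the $L^1$ distance follow directly from the decay of $h$.

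b) Choose Lipschitz functions $g_i:\R^m\to[0,1]$ with $g_i=\delta_{ij}$ on $\overline{B_{r_W}(\alpha_j)}$. Almost everywhere on $\{|u-\bar u|\le r_W\}$ we have $g_i(u)=\bar\chi_i$ and $\nabla g_i(u)=0$. Therefore
\[
c\le\bar E=-\sum_i\int\bar\chi_i\dv\xi_i\le C\Vol+C\sum_i\int|\nabla g_i(u)|\le C\Vol+C(E_0\Vol/\eps)^{1/2}.
\]
Hence $\Vol\ge c\eps$.
\end{proof}

\end{document}
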